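\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\id}{id}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Exponential decay of correlations without an area law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pure states of qubits on $\Z^D$ are considered, whose correlations decay exponentially, uniformly in the size and shape of the regions. For $D=1$ such states obey an area law, by a theorem of Brand\~ao and Horodecki, who asked whether this extends to higher dimensions. First, we use maximal flows to show that two regions of a random graph state are almost uncorrelated when their minimal cuts are well separated, and we build exact quantum codes with the same property. Concatenating these codes, we obtain for every $D\geq 64$ a state with exponential decay of correlations in which each large cube of side $\ell$ has entropy at least $\ell^{D-\varepsilon}$. Here $\varepsilon<1$, and $\varepsilon\to0$ as $D\to\infty$, so the area law fails. For $2\leq D\leq 63$ the question stays open, but we show that the one-dimensional bound, which is linear in the distance at which the decay sets in, is false for all $D\geq2$.
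\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two properties are commonly used to express that a pure state of a lattice system has only short range structure. The first is the \emph{area law}: the von Neumann entropy $H(\Lambda)$ of a region $\Lambda$ is at most proportional to the size of its boundary \cite{ECP}. The second concerns the quantity
\[
\Cor(X:Y)=\sup |\langle FG\rangle-\langle F\rangle\langle G\rangle|,
\]
where $F$ and $G$ are operators of norm at most one, acting on the regions $X$ and $Y$. A state has \emph{$(\xi,l_0)$-exponential decay of correlations} if $\Cor(X:Y)\leq 2^{-r/\xi}$ whenever $X$ and $Y$ are at distance $r\geq l_0$. No prefactor depending on the regions is allowed, so the condition is stronger than the usual clustering bound for gapped ground states \cite{HK,NS}.

It is natural to guess that the second property implies the first. The obstacle is \emph{data hiding}: two systems can be strongly entangled while all product observables are nearly uncorrelated, as happens for random states \cite{HLW} and quantum expanders \cite{H07}. Brand\~ao and Horodecki \cite{BH13,BH15} proved that on a ring the correlations cannot be hidden for all partitions at once. Every interval satisfies
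\begin{equation}\label{eq:BH}
H(\Lambda)\leq c'\,l_0\exp(c\,\xi\log\xi),
\end{equation}
a bound later improved by Cho \cite{Cho}. In both of their papers they ask whether a similar statement holds in higher dimensions.

As far as we know, this question has not been decided in any dimension $D\geq2$. Hastings \cite{H15} proposed a random tensor network on the line which combines large entropy with small correlations, leaving the decay as a conjecture. Mazhar and Shapiro \cite{MS} note that the area law can fail if clustering is required only of observables with bounded support. For gapped Hamiltonians, there are counterexamples on graphs other than a fixed lattice \cite{AHL} and for R\'enyi entropies of order below one \cite{Ku}, and a recent preprint gives the von Neumann area law in two dimensions \cite{OAI}.

Our purpose is to show that the implication is false in high dimensions. For each $D\geq64$ we construct one pure state of qubits on $\Z^D$ such that
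\begin{equation}\label{eq:main}
\Cor(X:Y)\leq 2^{-r/\xi}\qquad\text{and}\qquad H(\Lambda)\geq \ell^{D-\varepsilon}
\end{equation}
for all regions $X,Y$ at distance $r\geq l_0$ and all large cubes $\Lambda$ of side $\ell$. The exponent $\varepsilon$ is any number larger than $384/(7(D-9))$. It can be taken smaller than one, and for large $D$ the entropy is close to a volume law. In particular, an area law for gapped systems in all dimensions cannot be deduced from clustering alone.

The method comes from the work of Collins, Nechita and \.Zyczkowski on random graph states \cite{CNZ10,CNZ13}. They showed that the moments of a marginal are governed by a maximal flow, so that the ``area'' seen by the entropy is a minimal cut in the graph. We apply the flow argument to a doubled graph, where it controls correlation functions, and we design a graph in which the minimal cuts of separated regions never share an edge. That separated minimal surfaces should prevent the local extraction of entanglement was suggested in holography by Mori and Yoshida \cite{MY}. Our graph needs sites which carry many qubits. Such sites are produced from the lattice by repeated encoding, and it is here that the dimension has to be large.

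The material is arranged in the following order. Section \ref{sec:model} introduces the model and works out an example. Norm estimates are derived from flows in Section \ref{sec:flows}, and the graph is described in Section \ref{sec:cylinder}. In Section \ref{sec:codes} it is turned into a code. The lattice state is defined in Section \ref{sec:state}, and \eqref{eq:main} is proved in Section \ref{sec:main}. Section \ref{sec:low} contains what we can prove in low dimensions.

\section{Random graph states and maximal correlation}\label{sec:model}

Registers are measured in qubits, logarithms are in base two, and distances in $\mathbb R^D$ refer to the maximum norm. We write $\tr$ for the normalized trace, $\|O\|_2=(\tr O^*O)^{1/2}$, and $\Phi_{AZ}$ for the maximally entangled unit vector of two registers of equal size.

In \cite{CNZ10,CNZ13} the edges of a graph carry maximally entangled pairs and its vertices carry Haar unitaries. We use the variant in which the vertices carry random tensors \cite{HNQ,H17}. A \emph{network} is a finite graph whose vertices may also have open legs. Each edge or leg $e$ has an integer weight $w_e$ and stands for a register of $w_e$ qubits. At every vertex we place a tensor, all entries being independent standard complex Gaussians. Contraction along the edges leaves a tensor on the legs.

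Errors coming from many independent pieces will have to be combined without being added. The right tool is the quantum maximal correlation of Beigi \cite{Be}.

\begin{definition}
Let $\psi\neq0$ be a vector and let $X,Y$ be disjoint sets of registers. Let $\Pi_X$ be the orthogonal projection on $\{F\psi: F\text{ acts on }X\}$, so that $\Pi_\emptyset$ projects on $\mathbb C\psi$. We set
\[
\mu_\psi(X:Y)=\|\Pi_X\Pi_Y-\Pi_\emptyset\|.
\]
\end{definition}

Equivalently, $\mu_\psi$ is the best constant in $|\langle F\psi,G\psi\rangle|\leq\mu_\psi\|F\psi\|\|G\psi\|$, for $F$ on $X$ with $\langle\psi,F\psi\rangle=0$ and $G$ on $Y$. It is unchanged by isometries acting on $X$ or on $Y$, and it vanishes if $X$ or $Y$ is empty.

\begin{lemma}[see \cite{Be}]\label{lem:tensor}
If $\psi=\bigotimes_j\psi_j$, and $X_j,Y_j$ are the parts of $X,Y$ in the $j$-th factor, then $\mu_\psi(X:Y)\leq\max_j\mu_{\psi_j}(X_j:Y_j)$.
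\end{lemma}
\begin{proof}
We have $\Pi_X\Pi_Y=\bigotimes_j\Pi_{X_j}\Pi_{Y_j}$. The $j$-th factor is $1\oplus R_j$ in the decomposition $\mathbb C\psi_j\oplus\psi_j^\perp$, with $\|R_j\|=\mu_{\psi_j}(X_j:Y_j)\leq1$. Every direct summand of the product other than $\Pi_\emptyset$ contains some $R_j$.
\end{proof}

As an example, take a maximally entangled pair and rotate it by Pauli operators, selected by short \emph{key} registers. The loss of a single key hides the pair. The Pauli families used here are the small-bias families of Ambainis and Smith \cite{AS}.

\begin{lemma}\label{lem:keys}
Let $u\geq6$ and $m=2^{4u}$, and let $A$ have at most $2^u$ qubits. There are Pauli operators $p_1,\dots,p_m$ on $A$ such that, for all $0\leq h<h'\leq M$, the vector
\[
\varphi=m^{-M/2}\sum_{a\in[m]^M}p_{a_1}\cdots p_{a_M}\Phi_{AZ}\otimes|a_1,\dots,a_M\rangle
\]
satisfies $\mu_\varphi(A\,a_1\cdots a_h: Z\,a_{h'+1}\cdots a_M)\leq2^{-u-2}$.
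\end{lemma}
\begin{proof}
Draw the $p_a$ independently and uniformly. The map $\mathcal T(F)=m^{-1}\sum_a p_a^*Fp_a$ is diagonal in the Pauli basis, and each non-trivial eigenvalue is an average of $m$ independent signs. By Hoeffding's inequality, its modulus exceeds $2^{-u-2}$ with probability at most $2\exp(-2^{2u-5})$. There are fewer than $4^{2^u}$ such eigenvalues, so for some choice none of them does.

An operator applied to the $A$ half of $\Phi$ can be moved to $Z$ by transposition. Hence each party can undo, by a local unitary, the rotations controlled by its own keys, and these keys then factor out. For the remaining vector, $F$ on $A$ and $G$ on $Z$, we have $\langle F\varphi,G\varphi\rangle=\tr(\mathcal T^{h'-h}(F)^*G^{\mathsf T})$. Moreover $\langle\varphi,F\varphi\rangle=\tr F$, $\|F\varphi\|=\|F\|_2$ and $\|G\varphi\|=\|G\|_2$, which gives the claim.
\end{proof}

\section{Operator norms and maximal flows}\label{sec:flows}

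We begin with the flow argument of \cite{CNZ10,CNZ13}, applied to a moment whose order grows with the network.

\begin{theorem}\label{thm:flow}
Consider a network with $N$ vertices and total weight $w$. Divide its legs into row legs and column legs, so that its contraction is a matrix $T$. Let $c$ be the minimal weight of a set of edges and legs which separates the free ends of the row legs from those of the column legs. For every integer $p\geq \max(w,1)$,
\[
\E\|T\|\leq\sqrt2\,p^{N/2}\,2^{(w-c)/2}.
\]
\end{theorem}
\begin{proof}
Attach the column legs to a terminal labelled by $\id\in S_p$, and the row legs to a terminal labelled by a full cycle $\gamma$. Let $|\sigma|$ be $p$ minus the number of cycles of $\sigma$, so that $|\sigma^{-1}\sigma'|$ is a metric. Wick's formula gives
\[
\E\Tr(TT^*)^p=\sum_{(\sigma_v)\in S_p^N}\ \prod_{e=\{v,v'\}}2^{w_e(p-|\sigma_v^{-1}\sigma_{v'}|)},
\]
the product running over edges and legs. By the max-flow min-cut theorem, there are $c$ paths from $\id$ to $\gamma$ which together use each $e$ at most $w_e$ times. Along each path the distances add up to at least $|\gamma|=p-1$. The sum is therefore at most $p^{pN}2^{pw-(p-1)c}$. Take the root of order $2p$ and use $c\leq p$.
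\end{proof}

Next, take a network with vertex set $U$ and divide its legs into \emph{outputs} and two groups of \emph{inputs}, $x$ and $y$. For $S\subset U$, let $x(S)$ and $y(S)$ be the weights of the input legs attached to $S$. Let $\partial(S)$ be the weight of the output legs attached to $S$, plus that of the edges between $S$ and $U\setminus S$.

We view the contraction as a map $T$ from inputs to outputs, and multiply it by $2^{-w_e/2}$ for every edge and every output leg. With this normalization $\E\, T^*T=1$. For an operator $\Delta$ on the inputs, put
\[
\|\Delta\|_{x:y}=\sup\{|\tr \Delta(F\otimes G)|: F\text{ on }x,\ G\text{ on }y,\ \|F\|_2,\|G\|_2\leq1\}.
\]

\begin{theorem}\label{thm:centered}
Let $T'$ be a second copy of $T$, whose tensor at each vertex is either the same as in $T$ or independent of it. Put $\Delta=T^*T'-\E\,T^*T'$. For $g>0$ put $\eta_0=2(5w)^{|U|}2^{-g/2}$, where $w$ is the total weight.
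\begin{enumerate}
\item If $x(S)+y(S)+g\leq\partial(S)$ for all non-empty $S$, then $\E\|\Delta\|\leq\eta_0$.
\item If $|x(S)-y(S)|+g\leq\partial(S)$ for all non-empty $S$, then each of $\E\|\Delta\|_{x:y}$, $\E\|\tr_x\Delta\|$ and $\E\|\tr_y\Delta\|$ is at most $\eta_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
At a vertex with a shared tensor $\zeta$, write $\zeta\zeta^*=1+(\zeta\zeta^*-1)$ and expand. This gives $\Delta=\sum_{S\neq\emptyset}\Delta_S$, where $S$ is the set of vertices at which the term $1$ is not taken. It contains all the vertices with independent tensors.

The centered factors can be decoupled in the standard way. If $\zeta'$ is an independent copy of $\zeta$, then $\zeta_\pm=(\zeta\pm\zeta')/\sqrt2$ are independent standard Gaussian tensors, and
\[
\zeta\zeta^*-1=\E\,[\zeta_+\zeta_-^*+\zeta_-\zeta_+^*\mid\zeta].
\]
Thus, at the price of a factor $2^{|S|}$ in any expected norm, we may assume that the two copies are independent on $S$.

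Fix $S$. For $S'\subset S$, let $t(S')$ be the weight of the output legs at $S'$ and of the edges from $S'$ to $U\setminus S$. Let $e(S',S'')$ be the weight of the edges between two sets, and $e_0$ that of the edges inside $S$. Put $i(S')=x(S')+y(S')$, and note that $\partial(S')=t(S')+e(S',S\setminus S')$.

The operator $\Delta_S$ acts trivially on the inputs outside $S$. On the other inputs it is $2^{-e_0-t(S)}$ times the contraction of a \emph{doubled network}. This network consists of two copies of $S$, the two copies of a vertex $v$ being joined with weight $t(\{v\})$. Its total weight is $2e_0+t(S)+2i(S)\leq2w$. Apply Theorem \ref{thm:flow} with $p=2w$. For any division of the legs into rows and columns, with minimal cut $c$, the non-trivial factor of $\Delta_S$ has expected norm at most
\begin{equation}\label{eq:termS}
\sqrt2\,(4w)^{|S|}\,2^{-(c+t(S)-2i(S))/2},
\end{equation}
decoupling included.

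For (1), the rows are the legs of one copy and the columns those of the other. A cut is given by sets $S_1,S_2\subset S$, where $S_j$ consists of the vertices of the $j$-th copy which lie on the side of their own legs. Its weight is
\[
\sum_{j=1}^2\big[i(S\setminus S_j)+e(S_j,S\setminus S_j)\big]+t(S_1\cap S_2)+t(S\setminus(S_1\cup S_2)).
\]
Adding $t(S)-2i(S)$ gives
\[
\sum_{j=1}^2\big[\partial(S_j)-i(S_j)\big]+2t(S\setminus(S_1\cup S_2)).
\]
This is at least $g$ if some $S_j$ is non-empty, and it equals $2\partial(S)\geq g$ otherwise. Summing \eqref{eq:termS} over $S$ proves (1).

For (2), the rows are both copies of the $x$ legs and the columns both copies of the $y$ legs. Normalized partial traces do not increase $\|\cdot\|_2$, so $\|\Delta_S\|_{x:y}$ is at most $2^{-i(S)/2}$ times the norm of this matrix. It is therefore enough to show that $c+t(S)-i(S)\geq g$. Ignoring the edges between the two copies, we get
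\[
c\geq2\big[x(S_2)+y(S_1)+e(S_1,S_2)\big]
\]
for some partition $S=S_1\sqcup S_2$. Hence
\[
c+t(S)-i(S)\geq\big[\partial(S_1)+y(S_1)-x(S_1)\big]+\big[\partial(S_2)+x(S_2)-y(S_2)\big]\geq g .
\]
The bounds on the partial traces follow from (1), once the traced inputs are regarded as outputs.
\end{proof}

\section{A graph with disjoint minimal cuts}\label{sec:cylinder}

If the minimal cuts of two regions share an edge, one expects the regions to share a maximally entangled pair. We now describe a graph on which this does not occur for any two separated regions.

\begin{definition}
Let $M\geq3$ and $g\geq1$ be integers. The \emph{cylinder} is the network with vertex set $\cV=\Z_M\times\{1,\dots,M\}$ and the following weights. The horizontal edge from $(i,t)$ to $(i+1,t)$ has weight $(2t-1)g$. The vertical edge from $(i,t)$ to $(i,t+1)$ has weight $(4M^2-4t)g$, for $0\leq t\leq M$. The vertical edges with $t=0$ and $t=M$ are open legs, called the bottom and the top legs.
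\end{definition}

The total weight is at most $6M^4g$. For $X\subsetneq\Z_M$ and $W\subset\cV$, let $\cut_X(W)$ be the weight of the edges and legs with exactly one end in $W\cup(X\times\{0\})$. Write $X^+$ for $X$ together with its neighbours. The set $X$ is a union of maximal arcs, and we let $h_X(i)$ be the length of the arc containing $i$. Put
\[
W_X=\{(i,t): i\in X,\ 1\leq t\leq h_X(i)\}.
\]
For instance, if $M\geq6$ and $X$ is an arc of length $3$, then $W_X$ is a $3\times3$ square standing inside the $5\times5$ square $W_{X^+}$.

\begin{theorem}\label{thm:cylinder}
For $X\subsetneq\Z_M$ and every $W\neq W_X$, one has $\cut_X(W)\geq\cut_X(W_X)+g$. If $X^+\subset I\subsetneq\Z_M$, then $W_I$ contains $W_X$ and all the neighbours of $W_X$ in $\cV$.
\end{theorem}
\begin{proof}
Suppose first that $W=\{(i,t):i\in X,\ t\leq h_i\}$ for some heights $h_i\geq0$, and let $X_t=\{i\in X:h_i\geq t\}$. Then
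\[
\cut_X(W)/g=4M^2|X|+\sum_{t=1}^M\ \sum_{J\text{ maximal arc of }X_t}(4t-2-4|J|).
\]
Fix $t$ and a maximal arc of $X$, of length $h$. If $t>h$, every subarc contributes at least $2$, and the best choice is the empty set. If $t\leq h$, the whole arc contributes $4t-2-4h\leq-2$, and any other non-empty subset contributes at least $4$ more. Hence $W_X$ is optimal among the sets of this form, with a margin of $2g$.

A column in $X$ is cut an odd number of times, and any other column an even number of times. So every other $W$ cuts at least $|X|+2$ vertical edges. Since $|X|+2\leq M+1$,
\[
\cut_X(W)/g\geq(|X|+2)(4M^2-4M)\geq4M^2|X|+1=\cut_X(\emptyset)/g+1 .
\]
For the last claim, note that a maximal arc of $X$ of length $h$ lies, together with its two neighbours, in an arc of $I$ of length at least $h+2$.
\end{proof}

\section{Codes which hide correlations}\label{sec:codes}

The lattice state will contain infinitely many copies of the cylinder. To keep their errors from accumulating, we need codes which correct erasures \emph{exactly}.

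\begin{definition}
Let $V$ be an isometry whose output is divided into registers. A set $I$ of output registers is \emph{correctable} if $V^*OV$ is a scalar for every $O$ on $I$. The marginal $\rho_I$ then does not depend on the input.

We say that $X$ is \emph{$\delta$-hidden from $Y$ in $V$} if there is a correctable set $I$, containing all the outputs of $V$ in $X$ and none in $Y$, such that $\mu_\varphi(X\cap I:I')\leq\delta$ for a purification $\varphi_{II'}$ of $\rho_I$.
\end{definition}

If $X$ contains no output of $V$, then it is $0$-hidden, with $I=\emptyset$.

\begin{theorem}\label{thm:code}
There is a constant $u_0$ with the following property. Let $u\geq u_0$ and $3\leq M\leq u$ be integers, and put $\tau=50M^5u$. Let $n_i\geq0$, $i\in\Z_M$, be integers with sum $n\leq2^u$, and let $0\leq K\leq n-2\tau$. Call a set $I\subset\Z_M$ \emph{light} if
\[
n(I):=\sum_{i\in I}n_i\leq\frac{n-K}2-\tau .
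\]
There is an isometry $V$ from $K$ qubits to $M$ sites, site $i$ having $n_i+80M^4u$ qubits, such that for every light set $I$:
\begin{enumerate}
\item $I$ is correctable;
\item $H(\rho_I)\geq n(I)-\tau$;
\item every $X$ with $X^+\subset I$ is $2^{-u}$-hidden from the complement of $I$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the common purification.} Take the cylinder with $g=20M^2u$. Site $i$ consists of a register $A_i$ of $n_i$ qubits and of the bottom leg $Q_i$, which has $80M^4u$ qubits. The top legs form a register $Z'$ of at most $80M^5u$ qubits.

Give each vertex $v$ a family of $m=2^{4u}$ independent Gaussian tensors, selected by a key $a_v\in[m]$. For $a\in[m]^{\cV}$, let $T_a$ be the vector on $QZ'$ obtained by contracting the selected tensors. With the Pauli operators $p^{(i)}$ that Lemma \ref{lem:keys} provides for $A_i$, define
\[
P_a=\bigotimes_i p^{(i)}_{a_{(i,1)}}\cdots p^{(i)}_{a_{(i,M)}},\qquad
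\Psi=\sum_a P_a\Phi_{AZ}\otimes T_a .
\]

\emph{Step 2: choice of the tensors.} Let $X^+\subset I\subsetneq\Z_M$. Divide $\cV$ into
\[
W=W_X,\qquad U=W_I\setminus W_X,\qquad W'=\cV\setminus W_I.
\]
By Theorem \ref{thm:cylinder}, no edge joins $W$ to $W'$. Open the edges between $W$ and $U$, and call the resulting registers $x$ on the side of $W$ and $\bar x$ on the side of $U$. Define $y$ on the side of $W'$ and $\bar y$ on the side of $U$ in the same way.

These registers are the inputs of the three subnetworks, and the original legs are their outputs. For $S\subset U$ we have
\begin{align*}
\cut_X(W\cup S)-\cut_X(W)&=\partial(S)+\bar y(S)-\bar x(S),\\
\cut_I(W_I\setminus S)-\cut_I(W_I)&=\partial(S)+\bar x(S)-\bar y(S).
\end{align*}
So $U$ satisfies hypothesis (2) of Theorem \ref{thm:centered}. Likewise, removing $S\subset W$ from $W_X$ changes $\cut_X$ by $\partial(S)-x(S)$, and adding $S\subset W'$ to $W_I$ changes $\cut_I$ by $\partial(S)-y(S)$. So $W$ and $W'$ satisfy hypothesis (1).

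Let $T_W=\sum_{a\in[m]^W}T_{W,a}\otimes\langle a|$, where $T_{W,a}$ is the normalized map of the subnetwork with keys $a$. Define $T_U$ and $T_{W'}$ similarly. Put $\Delta=T_U^*T_U-1$, with blocks $\Delta_{aa'}$ in the key basis. Consider the five numbers
\begin{equation}\label{eq:five}
\|T_W^*T_W-1\|,\quad\|T_{W'}^*T_{W'}-1\|,\quad\|\tr_{\bar x}\Delta\|,\quad\|\tr_{\bar y}\Delta\|,\quad\sum_{a,a'}\|\Delta_{aa'}\|_{\bar x:\bar y}.
\end{equation}
Each is bounded by a sum over at most $m^{2M^2}=2^{8M^2u}$ blocks, and Theorem \ref{thm:centered} applies to every block. The total weight is at most $120u^7$. The sum of these numbers over all pairs $(X,I)$ therefore has expectation at most
\[
5\cdot4^M\cdot2^{8M^2u}\cdot2\,(600u^7)^{M^2}\,2^{-10M^2u}.
\]
For large $u_0$, this is less than $\eta:=2^{-u-4}$. We fix tensors for which all the numbers \eqref{eq:five} are at most $\eta$.

\emph{Step 3: correlations in $\Psi$.} Let $Y$ consist of $Z$, $Z'$ and the sites outside $I$. We claim that $\Psi\neq0$ and
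\begin{equation}\label{eq:muPsi}
\mu_\Psi(X:Y)\leq2^{-u}.
\end{equation}
After rescaling, $\Psi=(T_W\otimes T_U\otimes T_{W'})\chi$, where
\[
\chi=\chi_0\otimes\Phi_{x\bar x}\otimes\Phi_{y\bar y},\qquad \chi_0=m^{-M^2/2}\sum_aP_a\Phi_{AZ}\otimes|a\rangle .
\]
Let $X_1$ consist of $x$, the keys in $W$ and the $A_i$ with $i\in X$. Let $Y_1$ consist of $y$, $Z$, the keys in $W'$ and the $A_i$ with $i\notin I$.

The vector $\chi_0$ is a product over columns. A column $i\in X$ is as in Lemma \ref{lem:keys}, with $h=h_X(i)<h'=h_I(i)$. Every other factor of $\chi$ misses $X_1$ or $Y_1$. By Lemma \ref{lem:tensor},
\begin{equation}\label{eq:muchi}
\mu_\chi(X_1:Y_1)\leq2^{-u-2}.
\end{equation}

For $F$ on $X$ and $G$ on $Y$, the operators $F_1=T_W^*FT_W$ and $G_1=T_{W'}^*GT_{W'}$ act on $X_1$ and $Y_1$, and
\[
\langle F\Psi,G\Psi\rangle=\langle F_1\chi,(1+\Delta)G_1\chi\rangle .
\]
Expand $F_1=\sum_j F_j\otimes\sigma_j$ and $G_1=\sum_k G_k\otimes\sigma_k$ in the Pauli bases of $x$ and $y$. Expand also $\chi_0=\sum_a\chi_a\otimes|a\rangle$ in the keys of $U$. Then
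\[
\langle F_1\chi,\Delta G_1\chi\rangle=\sum_{a,a'}\sum_{j,k}c^{aa'}_{jk}\langle F_j\chi_a,G_k\chi_{a'}\rangle,\qquad c^{aa'}_{jk}=\tr\Delta_{aa'}(\bar\sigma_j\otimes\sigma_k^{\mathsf T}).
\]
The matrix $c^{aa'}$ has operator norm $\|\Delta_{aa'}\|_{\bar x:\bar y}$. Moreover $\sum_j\|F_j\chi_a\|^2\leq\|F_1\chi\|^2$ for each $a$, and likewise for $G$. Hence
\begin{equation}\label{eq:Delta}
|\langle F_1\chi,\Delta G_1\chi\rangle|\leq\eta\|F_1\chi\|\|G_1\chi\|.
\end{equation}

To compare the norms, use in turn $T_{W'}^*T_{W'}\geq1-\eta$, then $\tr_{\bar y}(1+\Delta)\geq1-\eta$, and then $T_WT_W^*\leq1+\eta$. This gives
\[
\|F\Psi\|^2\geq(1-\eta)^2\|FT_W\chi\|^2\geq\frac{(1-\eta)^2}{1+\eta}\|F_1\chi\|^2\geq\frac12\|F_1\chi\|^2 ,
\]
and the same holds for $G$. The choice $F=1$ shows that $\Psi\neq0$.

Assume now that $\langle\Psi,F\Psi\rangle=0$. Taking $G=1$, for which $\|G_1-1\|\leq\eta$, we get $|\langle F_1\chi,\chi\rangle|\leq3\eta\|F_1\chi\|$ from \eqref{eq:Delta}. For general $G$, \eqref{eq:muchi} and \eqref{eq:Delta} then yield
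\[
|\langle F\Psi,G\Psi\rangle|\leq(2^{-u-2}+4\eta)\|F_1\chi\|\|G_1\chi\|\leq2^{-u}\|F\Psi\|\|G\Psi\| .
\]
This proves \eqref{eq:muPsi}.

\emph{Step 4: the code.} Let $K_1$ be $K$ plus the size of $Z'$. Consider the operators $E=P_{a'}^*\sigma P_a$, where $\sigma$ is a Pauli operator on $\bigotimes_{i\in I}A_i$ for some light $I$. Up to phases, their number is at most
\[
2^M\cdot2^{n-K-2\tau}\cdot2^{8M^2u}<2^{n-K_1}.
\]
We use the Gilbert--Varshamov argument \cite{CRSS}. A non-scalar Pauli operator commutes with a uniformly random stabilizer group of rank $n-K_1$ with probability $(2^{n+K_1}-1)/(4^n-1)\leq2^{K_1-n}$. So there is a stabilizer group such that every non-scalar $E$ anticommutes with one of its elements. Its encoding isometry $C$, from $K_1$ qubits to $A$, satisfies $C^*EC=\tr E$ for all our operators $E$. Define
\[
V\zeta=\|\Psi\|^{-1}\sum_a(P_aC\otimes1_Q)(\zeta\otimes T_a),
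\]
with $\Psi$ as in Step 1, where $C$ acts on the input $\zeta$ and on $Z'$.

Let $O=\sigma\otimes O_Q$ act on a light set $I$. Then
\[
V^*OV=\|\Psi\|^{-2}\sum_{a,a'}\tr(P_{a'}^*\sigma P_a)\,\langle T_{a'},O_QT_a\rangle=\frac{\langle\Psi,O\Psi\rangle}{\|\Psi\|^2}.
\]
Thus $V$ is an isometry, $I$ is correctable, and $\Psi/\|\Psi\|$ purifies $\rho_I$. This proves (1), and (3) follows from \eqref{eq:muPsi}.

For (2), collect the terms with proportional $P_a$ and write $\Psi/\|\Psi\|=\sum_PP\Phi\otimes\zeta_P$. There are at most $2^{4M^2u}$ terms. The vectors $P\Phi$ are orthonormal, and each is maximally mixed on $A$. By the Cauchy--Schwarz inequality, the projection on $\Psi$ is at most $2^{4M^2u}\sum_P P\Phi\Phi^*P^*\otimes\zeta_P\zeta_P^*$. Hence $\|\rho_I\|\leq2^{4M^2u-n(I)}$.
\end{proof}

The next result shows how such codes are combined. Its error term does not depend on their number.

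\begin{theorem}\label{thm:compose}
Let $V=\bigotimes_bV_b$ be a finite product of isometries, called blocks, applied to an arbitrary input state. Let $X,Y$ be disjoint sets of output registers, and let $\cX,\cY$ be disjoint sets of blocks. Suppose that $X$ is $\delta$-hidden from $Y$ in every block outside $\cX$, and that $Y$ is $\delta$-hidden from $X$ in every block outside $\cY$. Then
\[
\Cor(X:Y)\leq\Cor(\text{inputs of }\cX:\text{inputs of }\cY)+2\delta .
\]
\end{theorem}
\begin{proof}
Purify the input, and let $\psi$ be the output vector. For $b\notin\cX$, let $I_b$ and $\varphi_b$ be as in the definition of hiding. By the uniqueness of dilations, $V_b\zeta=(1_{I_b}\otimes U_b)(\varphi_b\otimes\zeta)$, where the isometry $U_b$ maps $I_b'$ and the input to the outputs outside $I_b$. Thus $\psi=U(\varphi\otimes\psi')$, with $U=\bigotimes_{b\notin\cX} U_b$ and $\varphi=\bigotimes_{b\notin\cX}\varphi_b$.

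Let $F$ on $X$ and $G$ on $Y$ have norm at most one. The operator $F$ commutes with $U$, and $G'=U^*GU$ acts trivially on $I=\bigcup I_b$. With the projections defined by $\varphi$, the vector $F(\varphi\otimes\psi')$ lies in the range of $\Pi_{X\cap I}\otimes1$, and $G'(\varphi\otimes\psi')$ lies in the range of $\Pi_{I'}\otimes1$.

By Lemma \ref{lem:tensor}, inserting $\Pi_\emptyset\otimes1$ between these two vectors changes their scalar product by at most $\delta$. In other words,
\[
|\langle F\psi,G\psi\rangle-\langle\tilde F\psi,G\psi\rangle|\leq\delta,\qquad\tilde F=\langle\varphi|F|\varphi\rangle .
\]
The operator $\tilde F$ acts on the part of $X$ in the blocks of $\cX$. It has norm at most one and the same mean as $F$.

Exchanging the roles, we replace $G$ by an operator $\tilde G$ on the blocks of $\cY$, at a further cost $\delta$. Finally $V^*\tilde F^*\tilde GV=(V^*\tilde F^*V)(V^*\tilde GV)$, and these two factors act on the inputs of $\cX$ and of $\cY$.
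\end{proof}

\section{Defining the state on the lattice}\label{sec:state}

With $K=0$, Theorem \ref{thm:code} gives a state on $M$ sites with extensive entropy and small correlations, but each site needs about $M^6$ qubits. We obtain such sites by passing to sparser and sparser grids, whose vertices carry more and more qubits. The lines of each grid remain finely subdivided, so that a thin gap between two regions is still seen at every level.

Fix $D\geq64$ and real numbers $\kappa,\alpha$ with
\[
D-10<\kappa<D-9,\qquad 9<\alpha<\kappa/6 .
\]
Put $C_0=8000D^2$. Starting from a large integer $L_0$, define
\[
b_k=\lceil L_k^{1/7}\rceil,\qquad L_{k+1}=b_kL_k,\qquad s_k=C_0^kL_k,\qquad K_k=\lfloor L_k^\kappa\rfloor .
\]
Let $\Gamma_k$ be the nearest neighbour graph of the lattice $L_k\Z^D$, with each edge subdivided into $s_k$ equal edges. Each vertex of $\Gamma_k$ carries $K_k$ qubits.

The edges of $\Gamma_k$ have length at most one, and $\Gamma_0\subset\Z^D$ holds the physical system. The other sites of $\Z^D$ are in a fixed pure product state. For $X\subset\Gamma_k$, we write $X^+$ for $X$ together with its neighbours in $\Gamma_k$.

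A code is \emph{placed} on a finite connected set $\Omega\subset\Gamma_k$ in the following way. The walk around a spanning tree of $\Omega$ is a closed walk of length $M=2(|\Omega|-1)$, which visits each vertex at most $2D$ times. Each visit is one site of Theorem \ref{thm:code}, and we take $u=M$, so that $\tau=50M^6$. Each vertex of $\Omega$ has a prescribed \emph{share}. This is the number $n_i$ of one of its visits, and the other visits have $n_i=0$.

A set of vertices is called light if the set of its visits is light. Consecutive visits are adjacent in $\Gamma_k$, so Theorem \ref{thm:code} gives:
\begin{equation}\label{eq:hidden}
\text{if $X^+$ is light and disjoint from $Y$, then $X$ is $2^{-M}$-hidden from $Y$.}
\end{equation}

The qubits of $\Gamma_k$ are the outputs of the following \emph{blocks of level $k$}, which use disjoint registers.

\subsection*{Vertex blocks}
There is one for each vertex $z$ of $\Gamma_{k+1}$, and its input is the register of $K_{k+1}$ qubits at $z$. For $v\in L_{k+1}\Z^D$ let $B_v=\Gamma_k\cap(v+[0,L_{k+1})^D)$. These boxes are connected and have a common size $|B|$.

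Write $z=(1-\theta)v+\theta v'$, where $v,v'$ are neighbours in $L_{k+1}\Z^D$ and $0\leq\theta<1$. The code is placed on $B_v$ if $\theta=0$, and on $B_v\cup B_{v'}$ otherwise. With $\nu=\lfloor K_k/(8Ds_{k+1}^2)\rfloor$, the share of a vertex is $\nu s_{k+1}(1-\theta)$ in $B_v$ and $\nu s_{k+1}\theta$ in $B_{v'}$. The total is $n=\nu s_{k+1}|B|$.

Dividing the shares by $n$ gives a probability measure $\pi_z$ on $\Gamma_k$. The block lies within distance $2L_{k+1}$ of $z$.

\subsection*{Segment blocks}
These have no input. Consider the lengths $R=2^jL_k$ with $100L_{k+1}\leq R\leq L_k^\alpha$. On each line of $\Gamma_k$ parallel to the first axis, take all the half-open segments of length $R$ whose left end has first coordinate in $(R/8)\Z$. On each segment place a code with $K=0$, in which every vertex has share $f=\lfloor K_k/(32\alpha\log L_k)\rfloor$.

\medskip
Every qubit that is left over is a block by itself, with no input and with output $|0\rangle$.

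\begin{lemma}\label{lem:fit}
If $L_0$ is large enough, then at every level the codes exist and use at most $K_k$ qubits per vertex. They all have $M\geq100L_{k+1}$. Segment blocks satisfy $2\tau\leq f$. In the vertex block of $z$, every set $J$ with $\pi_z(J)\leq1/2-1/s_{k+1}$ is light.
\end{lemma}
\begin{proof}
We compare exponents of $L_k$. Since $L_k\geq L_0^{(8/7)^k}$, constants and the factors $C_0^k$ and $\log L_k$ are all $L_k^{o(1)}$ as $L_0\to\infty$, uniformly in $k$. Strict inequalities between exponents therefore suffice.

For a vertex block, $s_{k+1}$ has exponent $8/7$, while $|B|$ and $M$ have exponent $1+D/7$. The quantities $\tau$, $K_{k+1}$ and $\nu|B|$ have the exponents
\[
\frac{42+6D}7\ <\ \frac{8\kappa}7\ <\ \kappa+\frac{D-9}7 .
\]
Hence $2\tau\leq K_{k+1}\leq\nu|B|$. This gives $K_{k+1}\leq n-2\tau$, and also
\[
\frac{n-K_{k+1}}2-\tau\geq\frac n2-\nu|B|=\Big(\frac12-\frac1{s_{k+1}}\Big)n .
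\]
A vertex of $\Gamma_k$ belongs to at most $2Ds_{k+1}$ vertex blocks, and its shares add up to at most $K_k/4$. The additional qubits number at most $2Ds_{k+1}\cdot2D\cdot80M^5$. This has exponent $(43+5D)/7<\kappa$, so it is also at most $K_k/4$.

For a segment block, $M$ has exponent at most $\alpha$ and $f$ has exponent $\kappa>6\alpha$. So $2\tau\leq f$, and the block uses at most $2f$ qubits per vertex. A vertex lies in at most $8\alpha\log L_k$ segments, which thus use at most $K_k/2$ of its qubits.

Finally, $M\geq|B|\geq b_k^{D-1}L_{k+1}$ in the first case and $M\geq R$ in the second. In both cases $n$ is bounded by a fixed power of $L_k$, so $n\leq2^M$.
\end{proof}

The following lemma is what allows the construction to be iterated.

\begin{lemma}\label{lem:separate}
Let $X,Y\subset\Gamma_k$ be finite sets at graph distance at least $4$. In every segment block, $X^+$ or $Y^+$ is light. Let $X'$ be the set of $z\in\Gamma_{k+1}$ in whose block $X^+$ is not light, and define $Y'$ similarly. Then $X'$ and $Y'$ are at graph distance at least $4$ in $\Gamma_{k+1}$.
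\end{lemma}
\begin{proof}
The sets $X^+$ and $Y^+$ are disjoint and non-adjacent. Call the other vertices \emph{free}. A segment which meets both sets contains a free vertex, so one of the two sets has total share at most $(n-f)/2\leq n/2-\tau$. If a segment misses one of the sets, that set is light.

Write $s=s_{k+1}=C_0b_ks_k$, and let $\Omega$ be $B_v$ or $B_v\cup B_{v'}$. We first prove an isoperimetric bound: if $X^+$ and $Y^+$ each contain a tenth of $\Omega$, then a fraction at least $10/s$ of $\Omega$ is free.

Divide $\Omega$ into $N$ \emph{cells}. A cell consists of a point of $L_k\Z^D$ and of the subdivision vertices on the $D$ edges leaving it in the positive directions. The cells are connected and have a common size, at most $Ds_k$. They form a box with sides at most $2b_k$, and neighbouring cells contain adjacent vertices. A cell without free vertices lies in $X^+$ or in $Y^+$.

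Suppose that fewer than $N/20$ cells contain a free vertex. Then at least $N/20$ cells lie in $X^+$, and as many in $Y^+$. Join each cell of the first kind to each cell of the second by changing the coordinates in order. Every such path meets a cell with a free vertex, and a given cell lies on at most $2Db_kN$ paths. So, in all cases, at least $N/(800Db_k)$ cells contain a free vertex. The free fraction is at least $1/(800D^2b_ks_k)=10/s$, as claimed.

It follows that if $\pi_z(X^+)$ and $\pi_z(Y^+)$ are both at least $2/5$, then the free vertices have $\pi_z$-measure at least $5/s$. Indeed, for $\theta\leq1/4$ both sets contain a fraction $3/20$ of $B_v$, and we apply the bound to $B_v$. For $\theta\geq3/4$ we use $B_{v'}$. In between, $\pi_z$ lies between $1/2$ and $3/2$ times the uniform measure on $B_v\cup B_{v'}$, and we use this union.

Suppose now that $z\in X'$ and $z'\in Y'$ are at graph distance at most $3$. The measures of adjacent vertices differ by at most $1/s$ on any set. By Lemma \ref{lem:fit},
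\[
\pi_z(X^+)>\tfrac12-\tfrac1s,\qquad\pi_z(Y^+)>\tfrac12-\tfrac4s .
\]
Both numbers exceed $2/5$, and they leave less than $5/s$ for the free vertices. This is a contradiction.
\end{proof}

For a local operator $O$ on $\Gamma_k$, let $\cE_k(O)=V^*OV$, where $V$ is the product of the level $k$ blocks which meet the support of $O$. Then $\cE_k$ is a unital completely positive map into the local operators on $\Gamma_{k+1}$.

\begin{lemma}\label{lem:state}
For every local $O$ on $\Gamma_j$, the operator $\cE_k\cdots\cE_j(O)$ is a scalar $\omega_j(O)$ when $k$ is large. The states $\omega_j$ satisfy $\omega_j=\omega_{j+1}\circ\cE_j$, and $\omega_0$ is pure.
\end{lemma}
\begin{proof}
The map $\cE_k$ enlarges supports by at most $2L_{k+1}$. So the support of $O_k=\cE_{k-1}\cdots\cE_j(O)$ has diameter $O(L_k)$, and its measure under any $\pi_z$ is $O(b_k^{-D})$. For large $k$ it is correctable in every vertex block, and then $\cE_k(O_k)$ is a scalar. The relation between the states follows.

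Take $j=0$. We construct local projections $\Pi_k$ with
\[
\omega_k(\Pi_k)=1,\qquad\Pi_kO_k\Pi_k=\omega_0(O)\Pi_k,
\]
by descending induction. At a level where $O_k$ is a scalar, take $\Pi_k=1$. Given $\Pi_{k+1}$, put $\Pi_k=V\Pi_{k+1}V^*$. Here $V$ is the product of the blocks whose output meets the support of $O_k$ or whose input meets that of $\Pi_{k+1}$. Both properties are preserved.

If $\omega_0=(\omega'+\omega'')/2$ for two states $\omega',\omega''$, then $\omega'(\Pi_0)=1$, and hence $\omega'(O)=\omega_0(O)$. As $O$ was arbitrary, $\omega_0$ is pure.
\end{proof}

\section{Violation of the area law in high dimensions}\label{sec:main}

We can now state and prove the main result.

\begin{theorem}[Exponential decay without an area law]\label{thm:main}
Let $D\geq64$ and
\[
\varepsilon>\frac{384}{7(D-9)} .
\]
There are a pure state of qubits on $\Z^D$ and constants $\xi,l_0,\ell_0$ such that:
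\begin{enumerate}
\item $\Cor(X:Y)\leq2^{-r/\xi}$ for all finite sets $X,Y$ at distance $r\geq l_0$;
\item $H(\Lambda)\geq\ell^{D-\varepsilon}$ for every cube $\Lambda$ of side $\ell\geq\ell_0$.
\end{enumerate}
Since $384/(7(D-9))<1$, one can take $\varepsilon<1$, and then the area law fails.
\end{theorem}

\begin{proof}
Choose $\kappa$ close to $D-9$ and $\alpha$ close to $(D-9)/6$, so that
\[
\varepsilon':=\frac{8(D-1-\kappa)}{7\alpha}<\min(\varepsilon,1).
\]
We first consider the state $\omega_0$, which has $K_0$ qubits per site.

\emph{Decay of correlations.} Let $X_0,Y_0\subset\Gamma_0$ be finite sets at distance $r\geq32$. We define sets $X_k,Y_k\subset\Gamma_k$ at graph distance at least $4$, and apply Theorem \ref{thm:compose} at each level. A leftover qubit is put in $\cX$ if it lies in $X_k$, and in $\cY$ if it lies in $Y_k$.

As long as $L_{k+1}\leq r/100$, let $X_{k+1}$ be the set of $z$ whose block meets $X_k$, and define $Y_{k+1}$ similarly. The distance drops by at most $4L_{k+1}$ at each step, so it stays above $r/2$. In particular, no vertex block meets both sets.

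At such a level, put every block which meets only $X_k$ in $\cX$, and every block which meets only $Y_k$ in $\cY$. A segment which meets both sets has $M\geq r/2$. Put it in $\cX$ if $X_k^+$ is not light, and in $\cY$ if $Y_k^+$ is not light. By Lemma \ref{lem:separate}, these two cases exclude each other. By \eqref{eq:hidden},
\[
\Cor_{\omega_k}(X_k:Y_k)\leq\Cor_{\omega_{k+1}}(X_{k+1}:Y_{k+1})+2\cdot2^{-r/2}.
\]
There are at most $\log r$ such levels.

Once $L_{k+1}>r/100$, let $\cX$ contain the vertex and segment blocks in which $X_k^+$ is not light, and define $\cY$ similarly. Take $X_{k+1}=X_k'$ and $Y_{k+1}=Y_k'$ as in Lemma \ref{lem:separate}. By that lemma, $\cX$ and $\cY$ are disjoint and the graph distance remains at least $4$. By \eqref{eq:hidden} and Lemma \ref{lem:fit},
\[
\Cor_{\omega_k}(X_k:Y_k)\leq\Cor_{\omega_{k+1}}(X_{k+1}:Y_{k+1})+2\cdot2^{-100L_{k+1}}.
\]

The set $X_k$ has diameter $O(L_k)$, so it is eventually empty, as in the proof of Lemma \ref{lem:state}. Summing the errors, we obtain
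\[
\Cor_{\omega_0}(X_0:Y_0)\leq2^{1-r/2}\log r+4\cdot2^{-r}\leq2^{-r/4}.
\]

\emph{Entropy.} Let $\Lambda$ be a cube of large side $\ell$, and let $k$ be minimal with $\ell\leq L_k^\alpha$. Then $L_k\leq2\ell^{8/(7\alpha)}$ and $L_{k+1}=o(\ell)$. So level $k$ has segments of some length $R\in(\ell/4,\ell/2]$.

Consider the lines of $\Gamma_k$ in the first direction which cross $\Lambda$ and stay farther than $4L_k$ from its lateral faces. There are at least $c(\ell/L_k)^{D-1}$ of them, where $c$ denotes positive constants independent of $\ell$. On each line, choose a segment of length $R$ which crosses the right face of $\Lambda$ and has between $1/8$ and $1/4$ of its length inside.

Let $J$ and $J'$ be the inner and the outer part of this segment, with the vertices within distance $4L_k$ of the face removed. The segment has total share $n\geq fR\geq f\ell/4$, and its removed part carries $o(n)$ qubits. The set $J$ is light, with share at least $n/10$. The segment block is in a pure state, so by Theorem \ref{thm:code}(2) the mutual information of its registers in $J$ and $J'$ is at least
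\[
2H(J)-o(n)\geq 2(n/10-\tau)-o(n)\geq n/10 .
\]
Different segment blocks are in a product state, so these contributions add.

The register at a vertex of $\Gamma_k$ can be decoded from the physical sites within distance $\sum_{j=1}^k2L_j\leq4L_k$, by inverting vertex blocks level after level. Hence one channel on $\Lambda$ recovers all the sets $J$, and one channel on a finite region $\Lambda'$ outside $\Lambda$ recovers all the sets $J'$.

Mutual information does not increase under local channels, and that of $\Lambda$ and $\Lambda'$ is at most $2H(\Lambda)$. Therefore
\[
H(\Lambda)\geq c\Big(\frac\ell{L_k}\Big)^{D-1}f\ell\geq\frac{c\,\ell^D}{L_k^{D-1-\kappa}\log\ell}\geq\frac{c\,\ell^{D-\varepsilon'}}{\log\ell}.
\]

\emph{Passage to qubits.} Replace each site by a cube of fixed side which contains at least $K_0$ qubits. Distances are multiplied by this side, up to a bounded error, and (1) follows. A cube of side $\ell$ in the new lattice differs by $O(\ell^{D-1})$ qubits from a cube made of old sites. Since $\varepsilon'<\min(\varepsilon,1)$, this gives (2).
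\end{proof}

The theorem also has a finite-volume form. Given $\Lambda$, keep the finitely many blocks which determine its marginal in Lemma \ref{lem:state}, together with the vertex blocks needed to encode all their outputs down to level zero. Set all other registers to $|0\rangle$. The proof of (1) applies to any such subfamily. One obtains pure states on finite boxes, with the same $\xi$ and $l_0$, for which $H(\Lambda)/|\partial\Lambda|$ is unbounded.

\section{Some results in low dimensions}\label{sec:low}

Theorem \ref{thm:main} does not cover the dimensions of physical interest. There we can show only that the direct analogue of \eqref{eq:BH}, namely $H(\Lambda)\leq C(\xi)\,l_0\,|\partial\Lambda|$, is false. A single layer of codes is enough.

\begin{theorem}\label{thm:low}
Let $D\geq2$. There is $c>0$ such that, for every large integer $l$, some pure state of qubits on $\Z^D$ has $(1,4l)$-exponential decay of correlations and satisfies
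\[
H(\Lambda)\geq c\,l^{1+(D-1)/6}\,|\partial\Lambda|
\]
for some cube $\Lambda$.
\end{theorem}
\begin{proof}
Tile $\Z^D$ by cubic cells of side $l$. Group the cells into aligned rows of $j$ cells in the first direction, where $j$ is a multiple of $4$ of order $c_1l^{(D-1)/6}$.

On each row place the code of Theorem \ref{thm:code}, walking forth and back along the row. Take $K=0$, $M=2j-2$, $u=jl+1$, and the share $f=\lfloor l^D/2\rfloor$ for each cell. For small $c_1$ we have $2\tau\leq6400j^6l\leq f$, so the code fits into the cells. The remaining qubits are in the state $|0\rangle$.

Let $X$ and $Y$ be at distance $r\geq4l$, and enlarge them to unions of cells. If no row meets both sets, they are uncorrelated. Otherwise $r\leq jl$. Within a row, the cells of $X$ and those of $Y$ are at least $4$ apart. As in Lemma \ref{lem:separate}, one of $X^+$ and $Y^+$ is light in each row. Theorem \ref{thm:compose} gives $\Cor(X:Y)\leq2^{1-u}\leq2^{-r}$.

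Let $\Lambda$ be a cube of $(j/4)^D$ cells, whose left face lies at the beginning of the rows. It contains a quarter of each of $(j/4)^{D-1}$ rows, and each row contributes at least $fj/4-\tau\geq fj/8$ to the entropy. So $H(\Lambda)$ is at least a constant times $|\Lambda|$, which is of order $jl\,|\partial\Lambda|$.
\end{proof}

\section{Perspectives and open questions}

We have shown that exponential decay of correlations, even in its uniform form, does not force an area law on $\Z^D$ for $D\geq64$. For $2\leq D\leq63$ the question of Brand\~ao and Horodecki remains open, apart from the restriction given by Theorem \ref{thm:low}.

The threshold $64$ has two sources. A code of length $M$ needs an overhead of order $M^6$, and at every level the capacity of a line has to be shared among all the vertex blocks along an edge. Neither loss was optimized. However, we do not expect that tuning them will reach $D=3$. That would probably require treating the minimal cuts of all levels together.

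Our states are not translation invariant, and their tensors are obtained by a probabilistic argument. An invariant or an explicit example would be of interest.

Finally, the constraints which define our codes involve regions of every size, and we make no claim that the states are ground states of gapped local Hamiltonians. It is natural to ask whether constraints of this kind can be enforced locally, with a gap, when the dimension is large.

\end{document}
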